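\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\pn}[1]{\|#1\|_{\otimes}}

\title{Sum of Squares Lower Bounds from Pairwise Independence\\ without a Degree Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

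\begin{abstract}
We extend the Sum of Squares lower bound of Barak, Chan and Kothari to certificates of arbitrary degree. Let $P\subseteq\pmo^k$ support a pairwise independent distribution and let $\e>0$. We give an $n$-variable instance of \textsc{Max}$P$ with optimum at most $|P|/2^k+\e$ for which every identity $1-\e-\val=\sum_jp_j^2$ on the cube has $\sum_j\pn{p_j}^2\ge 2^{\Omega(n)}$. Here $\pn{p}$ is the least total weight needed to write $p$ as a combination of bounded product functions, and the $p_j$ may depend on the instance. For a large class of predicates, including 3SAT, the bound holds with perfect completeness. As a consequence, random 3-CNFs of constant density need tree-like cutting planes refutations of size $2^{\Omega(n)}$.
\end{abstract}

\section{Introduction}

A predicate $P$ is \emph{approximation resistant} for a class of algorithms if they cannot tell nearly satisfiable instances of its \emph{constraint satisfaction problem} (CSP) from instances on which a random assignment is nearly optimal. A central sufficient condition, due to Austrin and Mossel~\cite{AM}, is that $P$ support a \emph{pairwise independent} distribution, meaning one that is uniform on every pair of coordinates. Barak, Chan and Kothari~\cite{BCK} proved that this condition implies approximation resistance for the \emph{Sum of Squares} (SOS) hierarchy up to degree $\Omega(n)$.

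Degree, however, is a poor measure of how complicated a sum of squares is. An inconsistent system of parity equations may need degree $\Omega(n)$, and yet Gaussian elimination refutes it with $O(n)$ squares of three monomials each (see Appendix~\ref{sec:parity}). A degree bound likewise says nothing about a certificate that uses a congruence modulo $3$, or that splits into cases according to a single dense linear inequality. These functions have high degree, but each is a short combination of products $\prod_jg_j(x_j)$, and an algorithm can choose them after looking at the instance.

In this work we show that pairwise independence defeats all certificates built from such functions. We construct one pseudo-expectation, defined on every function on the cube, that is nonnegative up to an exponentially small error on the square of every short combination of products.

\subsection{Our results}

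We begin with the measure that replaces degree.

\begin{definition}[Product norm]
A \emph{product function} on $\pmo^n$ has the form $\prod_{j=1}^ng_j(x_j)$, where $g_j:\pmo\to\mathbb C$ and $|g_j|\le1$. The \emph{product norm} $\pn f$ is the infimum of $\sum_j|c_j|$ over all ways of writing $f=\sum_jc_j\phi_j$ with product functions $\phi_j$.
\end{definition}

This is the usual projective tensor norm. It is submultiplicative, and it does not increase when constants or literals are substituted for variables. We use three examples.
\begin{itemize}
\item A polynomial $p$ with $N$ monomials, of any degrees, has $\pn p^2\le N\,\E p^2$ by Cauchy--Schwarz. Here $\E$ is the uniform expectation.
\item The indicator of any system of linear equations over a finite abelian group is an average of product functions, so its norm is at most $1$.
\item The indicator of a halfspace has norm $O(n\log n)$. Indeed, its weights can be taken to be integers of size $2^{O(n\log n)}$~\cite{Mur}, and the Fourier coefficients of an interval in $\mathbb Z_M$ have total absolute value $O(\log M)$.
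\end{itemize}

\begin{definition}[Degree-free pseudo-expectation]
A \emph{degree-$d$ pseudo-expectation} is a linear functional $L$ on the real functions on $\pmo^n$ of degree at most $d$, with $L1=1$ and $Lp^2\ge0$ whenever $\deg p\le d/2$. A linear functional $\pE$ on \emph{all} real functions on $\pmo^n$ is a \emph{degree-free pseudo-expectation of strength $d$} if it restricts to a degree-$d$ pseudo-expectation and
\[
\pE\, p^2\ \ge\ -2^{-d}\,\pn p^2\qquad\text{for every }p:\pmo^n\to\R .
\]
\end{definition}

An \emph{instance} $\I$ is a list of \emph{clauses}. A clause $C$ is a $k$-tuple of literals on distinct variables, and $C(x)\in\pmo^k$ is the tuple of their values. A pseudo-expectation of degree at least $2k$ gives each $C(x)$ an actual probability distribution. We view a predicate as a set $P\subseteq\pmo^k$. Following Chan and Ng~\cite{CN}, we call $P$ \emph{lax} if for each $i\in[k]$ it contains two points that differ only in coordinate $i$. The whole cube is lax, as are $k$SAT and almost all predicates of large arity.

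\begin{theorem}[Main Result]\label{thm:main}
For every $k\ge3$ and $\e>0$ there are instances $\I_n$, with $n$ variables and $O(n)$ clauses, that have the following properties.
\begin{enumerate}
\item For all large $n$ and every $x\in\pmo^n$, the distribution of $C(x)$ for a random $C\in\I_n$ is $\e$-close to uniform in statistical distance.
\item Let $\mu$ be any pairwise independent distribution on $\pmo^k$, and let $P\supseteq\supp\,\mu$ be any lax set. There is $\delta>0$ such that, for all large $n$, there is a degree-free pseudo-expectation of strength $\delta n$ under which the distribution of every clause of $\I_n$ is supported on $P$ and $\e$-close to $\mu$. If $P=\supp\,\mu$, the distribution of every clause is exactly $\mu$.
\end{enumerate}
\end{theorem}

The main theorem of~\cite{BCK} gives an ordinary degree-$\delta n$ pseudo-expectation with clause distributions exactly $\mu$, and it also holds for our instances. For degree-free pseudo-expectations, exactness needs some hypothesis, since it fails whenever $\mu$ satisfies a parity equation (Observation~\ref{obs:parity}).

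Write $\val(x)$ for the fraction of clauses with $C(x)\in P$.

\begin{corollary}\label{cor:gap}
Let $k\ge3$, let $P\subseteq\pmo^k$ support a pairwise independent distribution, and let $\e>0$. There is $\delta>0$ such that for all large $n$ there is an $n$-variable instance with the following properties.
\begin{enumerate}
\item $\val(x)\le|P|/2^k+\e$ for every $x\in\pmo^n$.
\item If $c\le1-\e$ and $c-\val=\sum_jp_j^2$ on $\pmo^n$, then $\sum_j\pn{p_j}^2\ge2^{\delta n}$. In particular, some $p_j$ has at least $2^{\delta n}$ monomials.
\end{enumerate}
If $P$ is lax, part 2 holds for every $c\le1-2^{-\delta n}$.
\end{corollary}

The exponential rate is optimal up to the value of $\delta$, since the single function $\sqrt{c-\val}$ has at most $2^n$ monomials. For $k$SAT the result carries over to the standard random model.

\begin{corollary}\label{cor:cnf}
Fix $k\ge3$ and $\Delta>0$. With probability $1-o(1)$, a random $k$-CNF with $\Delta n$ clauses has a degree-free pseudo-expectation of strength $\Omega(n)$ under which every clause holds with probability $1$. Consequently, each of its tree-like cutting planes refutations has $2^{\Omega(n)}$ lines, even with unbounded coefficients and semantic inferences.
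\end{corollary}

\begin{remark}\label{rem:open}
Two stronger statements remain unproved here. The first is that exact clause distributions are possible for every pairwise independent $\mu$ that satisfies no nontrivial linear equation over an abelian group. We need more, namely that no coordinate of $\mu$ be a function of the others. The second is that the number of product functions can replace their total weight. We obtain this for monomials only.
\end{remark}

\subsection{Related works}

Linear-degree lower bounds for parity constraints are due to Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. After~\cite{BCK}, Kothari, Mori, O'Donnell and Witmer~\cite{KMOW} treated $t$-wise uniform distributions at all densities. Chan, d'Orsi and Xu~\cite{CDX} allowed non-uniform marginals. They also proved lower bounds for hierarchies that pair a convex relaxation with affine integer programming, in the line of~\cite{CN}. In these results the polynomials being squared have low degree.

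Kothari and Lin~\cite{KL}, improving on Lee, Raghavendra and Steurer~\cite{LRS}, showed that semidefinite extended formulations need size $\exp(\Omega(n/\log^2n))$ to beat a random assignment for pairwise independent predicates. In that model the squared functions are arbitrary, but they lie in a space fixed before the instance is given. In ours they are structured, but may be chosen for the instance.

The closest earlier work is by Sokolov~\cite{Sok}, who proved exponential lower bounds on the number of monomials in SOS refutations over $\pm1$ variables, for random CNFs of sufficiently large constant width. We take from him the idea of averaging over variables on which the constraints no longer depend, and for monomials our argument is close to his. The new work lies in handling all product functions, which are neither orthogonal nor linearly independent. For this we use analytic continuation in the manner of Barvinok's interpolation method~\cite{Bar}.

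Cutting planes lower bounds for random CNFs of logarithmic width, even for dag-like proofs, are due to Fleming, Pankratov, Pitassi and Robere~\cite{FPPR} and to Hrube\v s and Pudl\'ak~\cite{HP}. We know of no earlier superpolynomial tree-like bound for random CNFs of constant width.

\section{Overview of our proof}

Our instances are random, with a few clauses removed, and we use the pseudo-expectation of~\cite{BCK} as a building block. Every product function is, up to phases, an average of the exponentials
\[
e_\theta(x)=e^{\ii\langle\theta,x\rangle}=\prod_j(\cos\theta_j+\ii x_j\sin\theta_j),\qquad\theta\in\R^n .
\]
So we must make $\sum_{j,l}c_j\bar c_l\,\pE\, e_{\theta_j-\theta_l}$ almost nonnegative. The \emph{weight} $w(\theta)=\sum_j\sin^2\theta_j$ plays the role of degree. If $w(\theta)$ is a small multiple of $n$, then $e_\theta$ is exponentially close to a low-degree polynomial. Ordinary positivity therefore handles any cluster of frequencies that are all near one another, wherever the cluster lies.

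To separate distant frequencies, we fix the neighbors of a sparse random set $U$ of variables so that the clauses hold for every value of $x_U$. This is where laxness is used. Averaging over $x_U$ multiplies the $(j,l)$ term by $\prod_{u\in U}\cos(\theta_{j,u}-\theta_{l,u})$. For monomials this factor is $0$ or $1$, and the sum splits into blocks. In general there are no blocks, because a chain of nearby frequencies can join two distant ones. We instead write the factor as an average of rank-one kernels. In a typical one, all but an exponentially small part of the coefficient mass lies in a single cluster.

\paragraph{Handling linear dependencies.}
This argument suggests setting $\pE\, e_\theta=0$ whenever $w(\theta)$ is large. That rule need not define a linear functional, since the $e_\theta$ satisfy many linear relations on the cube. We show that it is exponentially close to a rule that does. Multiply the degree-$j$ part of $e_\theta$ by $t^j$, and consider its pseudo-expectation as a polynomial in $t$. Positivity bounds this polynomial by a constant on $[-1,1]$, and independence of distant variables bounds it by $e^{O(w(\theta))}$ on a disc. Analytic continuation then recovers its value at $t=1$ from its first $\gamma n$ coefficients, for any small $\gamma>0$, by a linear formula that does not depend on $\theta$.

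\section{Preliminaries}

Write $\chi_S=\prod_{j\in S}x_j$ and $f=\sum_S\hat f(S)\chi_S$. Every point of the unit disc is the midpoint of two points of the unit circle. Hence the infimum defining $\pn f$ is unchanged if we allow only $\phi_j=e_{\theta_j}$. Also $\sqrt w$ satisfies the triangle inequality, because $|\sin(a+b)|\le|\sin a|+|\sin b|$.

We extend a pseudo-expectation $L$ of even degree $D$ to all complex functions by linearity and by setting $L\chi_S=0$ for $|S|>D$. Writing $\chi_S$ as a product of two monomials of degree at most $D/2$ shows that $|L\chi_S|\le1$. The norm $\|f\|_*=\sum_S2^{|S|}|\hat f(S)|$ is submultiplicative, and
\begin{equation}\label{eq:star}
\|e_\theta\|_*\le\prod_j(1+2|\sin\theta_j|)\le\exp\big(2\sqrt{n\,w(\theta)}\big).
\end{equation}

\begin{lemma}\label{lem:trunc}
For all complex functions $f,a,b$,
\[
L|f|^2\ge-2^{1-D/2}\|f\|_*^2,\qquad
|L(ab)|\le\tfrac12L|a|^2+\tfrac12L|b|^2+2^{-D/2}(\|a\|_*+\|b\|_*)^2 .
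\]
\end{lemma}

\begin{proof}
Write $f=f_0+f_1$, where $f_0$ is the part of degree at most $D/2$. Then $L|f_0|^2\ge0$. The Fourier coefficients of $|f|^2-|f_0|^2=f_1\bar f+f_0\bar f_1$ have total absolute value at most $2^{1-D/2}\|f\|_*^2$. This gives the first bound. For the second, take $f=a-\zeta\bar b$ with a suitable $|\zeta|=1$.
\end{proof}

Paths and cycles in an instance alternate between distinct variables and distinct clauses, and their length is the number of clauses. Distance and girth are defined accordingly. An instance is \emph{$(s,\xi)$-expanding} if any $t\le s$ clauses cover at least $(k-1-\xi)t$ variables. It is \emph{$(\alpha,B)$-nice} if it is $(\alpha n,1/200)$-expanding, has girth at least $\alpha\log n$, and has every variable in at most $B$ clauses. Deleting clauses preserves niceness.

A set $A$ of variables is \emph{closed} if it contains all clauses of every path of length at most $3$ between two of its elements. The following is the only result of~\cite{BCK} that we use.

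\begin{fact}[{\cite[Sections 4 and 6]{BCK}}]\label{fact:bck}
For every $k\ge3$ and $\alpha>0$ there is $\alpha_0>0$ such that the following holds for large $n$. Let $\I$ be $(\alpha n,1/200)$-expanding with girth at least $\alpha\log n$, and let $\mu$ be pairwise independent. Then there is a pseudo-expectation of degree $\alpha_0n$ that agrees, on every closed set $A$ with $|A|\le\alpha_0n$, with the distribution
\[
\nu_A(x)\ \propto\ \prod_{C\subseteq A}\mu(C(x)).
\]
\end{fact}

Suppose $A$ is a union of trees at mutual distance at least $4$, each being a single variable or having at most four clauses. By the girth bound, $A$ is closed and contains no other clause. Under $\nu_A$ the trees are independent. Each tree can be sampled by choosing a root uniformly and then drawing each clause from $\mu$, conditioned on its parent variable. By pairwise independence, every other variable of the tree is uniform and independent of the root.

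A \emph{random instance of density $\Delta$} has $\Delta n$ independent uniformly random clauses. The next lemma is standard and is proved in Appendix~\ref{sec:nice}.

\begin{lemma}\label{lem:random}
For every $k\ge3$ and $\Delta>0$ there is $\alpha>0$ such that, for every $\gamma>0$, there is $B$ with the following property. With probability $1-o(1)$, a random instance of density $\Delta$ is $(\alpha n,1/(200k))$-expanding and has at most $\gamma n$ \emph{bad} clauses. A clause is bad if it lies on a cycle shorter than $\alpha\log n$, or has a variable that occurs in more than $B$ clauses.
\end{lemma}

\section{Free variables, and the restricted pseudo-expectations}\label{sec:free}

A \emph{restriction} $\omega$ declares each variable to be \emph{free}, \emph{fixed} to a value, or \emph{live}. Let $U_\omega$ be the set of free variables and $V_\omega$ the set of live ones. For a function $f$, let $R_\omega f$ be the function of $x_{V_\omega}$ obtained by substituting the fixed values and averaging uniformly over the free variables.

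\begin{definition}[Flatness]
A pseudo-expectation $L$ is \emph{$T$-flat} if its variables can be split into $T$ classes so that $L\chi_S=0$ for every nonempty $S$ inside one class.
\end{definition}

\begin{lemma}[Restrictions]\label{lem:restrict}
Fix $\alpha,B,\e>0$, a pairwise independent $\mu$ and a lax $P\supseteq\supp\,\mu$. There are $\alpha_1,\eta>0$ and a power of two $T\ge2$ such that the following holds for large $n$. Every $(\alpha,B)$-nice instance $\I$ has a random restriction $\omega$, together with $T$-flat pseudo-expectations $L_\omega$ on $V_\omega$ of even degree $D\ge\alpha_1n$, such that:
\begin{enumerate}
\item For every $s\in[0,1]^n$, $\ \E_\omega\prod_{u\in U_\omega}(1-s_u)\le2\exp(-\eta\sum_js_j)$.
\item Under the functional $f\mapsto\E_\omega L_\omega(R_\omega f)$, the distribution of each clause is supported on $P$ and $\e$-close to $\mu$. It equals $\mu$ if $P=\supp\,\mu$.
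\end{enumerate}
\end{lemma}

\subsection{Choosing the restriction}

Let $T\ge2$ be a power of two, depending only on $k$ and $B$, that bounds the size of every ball of radius $44$. Color the variables greedily with $T$ colors so that variables of the same color are at distance at least $45$.

Let $q\le1/(2T)$ be a small constant. \emph{Draw} each variable independently with probability $q$. \emph{Select} a drawn variable if no other drawn variable lies within distance $22$ of it. As an exception, if more than $2qn$ variables are drawn, select none.

For a selected variable $u$, let $N(u)$ consist of $u$ and its neighbors. The clauses containing $u$ meet only in $u$. Since $P$ is lax, there is an assignment $\sigma_u$ to $N(u)\setminus\{u\}$ that puts all these clauses in $P$ for both values of $x_u$. We treat the selected variables independently, as follows.
\begin{itemize}
\item If $P\ne\supp\,\mu$, fix the neighbors of $u$ to $\sigma_u$ and declare $u$ free. Put $q_0=1$.
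\item If $P=\supp\,\mu$, put $q_0=(\min_{y\in P}\mu(y))^B$. Each of the two extensions of $\sigma_u$ has probability at least $q_0/2$ under $\nu_{N(u)}$. So $\nu_{N(u)}=q_0\lambda_u+(1-q_0)\lambda'_u$, where $\lambda_u$ is uniform on these two extensions and $\lambda'_u$ is a distribution. With probability $q_0$, fix the neighbors to $\sigma_u$ and declare $u$ free. Otherwise fix all of $N(u)$ to a sample from $\lambda'_u$.
\end{itemize}
All remaining variables are live.

\begin{proof}[Proof of Lemma~\ref{lem:restrict}, part 1]
Ignore the exception for a moment. Each variable is then free with probability at least $q(1-qT)q_0\ge qq_0/2$. Within one color class these events are independent, since they depend on disjoint balls. Some class carries at least a $1/T$ fraction of $\sum_js_j$. The expectation is therefore at most $\exp(-\eta\sum_js_j)$, where $\eta=qq_0/(2T)$. By the Chernoff bound, the exception has probability at most $e^{-qn/3}\le\exp(-\eta\sum_js_j)$.
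\end{proof}

\subsection{Definition of $L_\omega$ and its basic properties}

Delete the clauses that contain a selected variable, and call the result $\I_\omega$. Let $L^0$ be the pseudo-expectation that Fact~\ref{fact:bck} gives for $\I_\omega$. Let $W$ be the set of neighbors of selected variables, and let $\sigma$ be their fixed values. We take $q$ small enough that $|W|\le\alpha_0n/(6k)$ always, and that $k^2Bq\le\e$. Choose an even $D$ between $\alpha_0n/4$ and $\alpha_0n/2$, and put $\alpha_1=\alpha_0/4$. For functions $f$ of $x_{V_\omega}$ of degree at most $D$, define
\[
L_\omega f=2^{|W|}\,L^0\big(\mathbf 1[x_W=\sigma]\,f\big).
\]

In the rest of this section, distances are measured in $\I_\omega$ unless stated otherwise. Any two elements of $W$ are at distance at least $20$. For neighbors of different selected variables this follows from the selection rule. For neighbors of the same one it follows from the girth of $\I$.

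\begin{claim}
$L_\omega$ is a $T$-flat pseudo-expectation of degree $D$.
\end{claim}

\begin{proof}
Let $S$ be a set of at most $D$ live variables of one color. The pairs in $S\times W$ at distance at most $3$ form a matching. Add to $S\cup W$ a shortest path for each such pair. The result is a union of paths and single variables at mutual distance at least $4$, of total size at most $D+3k|W|\le\alpha_0n$. By the discussion after Fact~\ref{fact:bck}, $x_{S\cup W}$ is uniform under $L^0$. Hence $L_\omega1=1$, and $L_\omega\chi_S=0$ for nonempty $S$.

Positivity holds because $\mathbf 1[x_W=\sigma]\,p^2$ is the square of a polynomial of degree at most $|W|+\deg p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:restrict}, part 2]
Let $C\in\I_\omega$. At most one element of $W$ is within distance $3$ of $C$. Apply Fact~\ref{fact:bck} to the union of $W$, $C$, and a shortest path from that element to $C$ if there is one. It shows that, given $\omega$, the distribution of $C(x)$ is $\mu$ if $C$ misses $W$. Otherwise it is $\mu$ conditioned on the value of the one fixed variable of $C$. A deleted clause lies in $P$ by construction. So all clause distributions are supported on $P$.

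Given $\omega$, the distribution of a clause can differ from $\mu$ only if a selected variable lies within distance $1$ of it in $\I$. This has probability at most $k^2Bq\le\e$.

Finally, let $P=\supp\,\mu$ and condition on the selected set. For each selected $u$, averaging over the remaining choices gives $x_{N(u)}$ the distribution $\nu_{N(u)}$. So each deleted clause has distribution $\mu$. Each variable of $W$ is uniform, so the clauses of $\I_\omega$ that contain it also have distribution $\mu$.
\end{proof}

\section{Extension to all product functions}\label{sec:extend}

Throughout this section, $L$ is a $T$-flat pseudo-expectation of even degree $D\ge\alpha_1n$ on at most $n$ variables, and $T\ge2$ is a power of two. Set $\beta=(\alpha_1/(32T))^2$, so that
\begin{equation}\label{eq:beta}
e^{4T\sqrt\beta\,n}\le2^{D/4}.
\end{equation}
Define $F(\theta)=Le_\theta$ if $w(\theta)\le\beta n$, and $F(\theta)=0$ otherwise. Lemma~\ref{lem:trunc} with $a=e_\theta$ and $b=1$, together with \eqref{eq:star} and \eqref{eq:beta}, gives
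\begin{equation}\label{eq:bounded}
|F(\theta)|\le1+4\cdot2^{-D/4}\le2 .
\end{equation}
The main result of this section is that $F$ is close to a linear functional.

\begin{lemma}[Extension]\label{lem:extend}
For every $\kappa>0$ there is $\delta_1=\delta_1(\alpha_1,T,\kappa)\in(0,\alpha_1)$ such that the following holds for large $n$. There is a real linear functional $\Lambda$ on all functions that agrees with $L$ up to degree $\delta_1n$ and satisfies
\[
|\Lambda e_\theta-F(\theta)|\le2^{-\delta_1n}e^{\kappa w(\theta)}\qquad\text{for every }\theta .
\]
\end{lemma}

For each $\theta$, consider the polynomial
\[
Z_\theta(t)=L\prod_j(\cos\theta_j+\ii tx_j\sin\theta_j)=\sum_St^{|S|}\,\hat e_\theta(S)\,L\chi_S .
\]

\begin{claim}\label{clm:Z}
If $w(\theta)\le\beta n$, then $|Z_\theta(t)|\le2$ for $t\in[-1,1]$, and $|Z_\theta(t)|\le2e^{4T^2w(\theta)}$ for complex $|t|\le2$.
\end{claim}

We derive the lemma from the claim and then prove the claim.

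\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Put $\tau=\min\{1,\kappa/(4T^2)\}$. Let $\Omega$ be the open ellipse $\{(z+z^{-1})/2:1\le|z|<2^\tau\}$. It contains $[-1,1]$ and lies in the disc of radius $2$. Apply Hadamard's three circles theorem to $Z_\theta((z+z^{-1})/2)$ on $1\le|z|\le2$. By Claim~\ref{clm:Z},
\begin{equation}\label{eq:ellipse}
\sup_\Omega|Z_\theta|\le2e^{\kappa w(\theta)}\qquad\text{whenever }w(\theta)\le\beta n .
\end{equation}

Let $\varphi$ be the conformal map of the unit disc onto $\Omega$ with $\varphi(0)=0$ and $\varphi'(0)>0$. By symmetry it has real Taylor coefficients, and $\varphi(\rho)=1$ for some $\rho\in(0,1)$ that depends only on $\tau$. Let $\ell=\lfloor\gamma n\rfloor$, with $\gamma>0$ chosen below. For a polynomial $Z$, let $\Sigma(Z)$ be the degree-$\ell$ Taylor polynomial of $Z\circ\varphi$ at $0$, evaluated at $\rho$. The map $\Sigma$ is linear, and Cauchy's coefficient estimate gives
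\begin{equation}\label{eq:cauchy}
|\Sigma(Z)-Z(1)|\le\frac{\rho^\ell}{1-\rho}\,\sup_\Omega|Z| .
\end{equation}
Put $g_j=\Sigma(t^j)$. These numbers are real, they vanish for $j>\ell$, and $|g_j-1|\le2^j\rho^\ell/(1-\rho)$. With $d=\lfloor\delta_1n\rfloor\le\ell$, define
\[
\Lambda\chi_S=\begin{cases}L\chi_S&\text{if }|S|\le d,\\ g_{|S|}\,L\chi_S&\text{otherwise.}\end{cases}
\]

Suppose first that $w(\theta)>\beta n$, so that $F(\theta)=0$. Since $|\hat e_\theta(S)|\le1$, for small enough $\gamma$ we have
\[
|\Lambda e_\theta|\le\Big(1+\frac{2^\ell}{1-\rho}\Big)\binom n{\le\ell}\le e^{\kappa\beta n/2}\le e^{-\kappa\beta n/2}\,e^{\kappa w(\theta)} .
\]
Fix such a $\gamma$, and suppose now that $w(\theta)\le\beta n$. Then $F(\theta)=Z_\theta(1)$ and
\[
\Lambda e_\theta=\Sigma(Z_\theta)+\sum_{|S|\le d}(1-g_{|S|})\,\hat e_\theta(S)\,L\chi_S .
\]
By \eqref{eq:ellipse} and \eqref{eq:cauchy},
\[
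|\Lambda e_\theta-F(\theta)|\le\frac{\rho^\ell}{1-\rho}\Big(2e^{\kappa w(\theta)}+2^d\binom n{\le d}\Big).
\]
For small enough $\delta_1$ we have $2^d\binom n{\le d}\le\rho^{-\ell/2}$. After decreasing $\delta_1$ further, the error in both cases is at most $2^{-\delta_1n}e^{\kappa w(\theta)}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:Z}]
We have
\[
\cos\theta_j+\ii tx_j\sin\theta_j=\tfrac{1+t}2e^{\ii\theta_jx_j}+\tfrac{1-t}2e^{-\ii\theta_jx_j}.
\]
For $t\in[-1,1]$, therefore, $Z_\theta(t)$ is an average of values $Le_{\theta'}$ with $w(\theta')=w(\theta)$. The first bound follows from \eqref{eq:bounded}.

Now let $|t|\le2$. Write $Z_\theta(t)=L(f_1\cdots f_T)$, where $f_r$ collects the factors from the $r$th class. As in \eqref{eq:star}, $\|f_r\|_*\le e^{4\sqrt\beta\,n}$. Split $[T]$ into two halves and apply Lemma~\ref{lem:trunc}. This leaves the average of two terms $L\prod_{r\in J}|f_r|^2$, one for each half $J$. Continue by splitting each $J$ in half. At every stage the terms have the form $L\prod_{r\in J}|f_r|^{T/|J|}$. In each application, $a$ and $b$ are products of $T/2$ functions among the $f_r$ and $\bar f_r$. By \eqref{eq:beta}, each of the $\log_2T$ stages adds an error of at most $4\cdot2^{-D/4}$. Thus, for large $n$,
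\[
|Z_\theta(t)|\le1+\frac1T\sum_rL|f_r|^T=1+\frac1T\sum_r\E|f_r|^T,
\]
where the equality is flatness.

It remains to bound a uniform expectation. With $s_j=\sin^2\theta_j$,
\[
|\cos\theta_j+\ii tx_j\sin\theta_j|^2=1+(|t|^2-1)s_j+h_jx_j\le e^{3s_j+h_jx_j},
\]
where $h_j=-2\,\mathrm{Im}(t)\sin\theta_j\cos\theta_j$ satisfies $h_j^2\le16s_j$. The $T/2$ power of the right side has expectation $e^{3Ts_j/2}\cosh(Th_j/2)\le e^{4T^2s_j}$. Multiplying over the class gives $\E|f_r|^T\le e^{4T^2w(\theta)}$.
\end{proof}

\section{$\pE$ is nearly positive on all squares}\label{sec:psd}

Our results follow from the next lemma.

\begin{lemma}[Main Lemma]\label{lem:main}
Fix $\alpha,B,\e>0$, a pairwise independent $\mu$ and a lax $P\supseteq\supp\,\mu$. There is $\delta>0$ such that, for large $n$, every $(\alpha,B)$-nice instance has a degree-free pseudo-expectation of strength $\delta n$ whose clause distributions are as in part 2 of Theorem~\ref{thm:main}.
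\end{lemma}

We deduce the theorem and its corollaries before proving the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a random instance with $m=\lceil2/\e^2\rceil n$ clauses. For fixed $x$, the tuples $C(x)$ are independent and uniform. Use Hoeffding's inequality and a union bound over $x$ and over subsets of $\pmo^k$. Except with probability $2^n2^{2^k}e^{-\e^2m/2}=o(1)$, every $x$ induces a distribution that is $\e/2$-close to uniform. By Lemma~\ref{lem:random}, deleting at most $\e m/2$ bad clauses leaves a nice instance. The deletion moves each induced distribution by at most $\e/2$. This proves part 1, and Lemma~\ref{lem:main} gives part 2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Apply Theorem~\ref{thm:main} with error $\e/2$, taking the whole cube as the lax set. Let $\delta'n$ be the resulting strength. Then $\pE\,\val\ge1-\e/2$, and so
\[
-\e/2\ \ge\ \pE(c-\val)\ \ge\ -2^{-\delta'n}\sum_j\pn{p_j}^2 .
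\]
If $P$ is lax we use $P$ as the lax set. Then $\pE\,\val=1$, and $\e/2$ may be replaced by $1-c$. In both cases $\delta=\delta'/2$ works. If every $p_j$ has at most $N$ monomials, then $\sum_j\pn{p_j}^2\le N\,\E(c-\val)\le N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cnf}]
By Lemma~\ref{lem:subst}, some substitution of constants and literals turns the formula into a nice $k$-CNF. The $k$SAT predicate is lax, and it supports the uniform distribution on a parity class, which is pairwise independent. Apply Lemma~\ref{lem:main} and compose $\pE$ with the substitution. Neither degree nor product norm increases under substitution, so the first assertion follows.

In a semantic refutation, every line is a halfspace. It is a clause, or is valid on the cube, or is implied on the cube by two earlier lines. The last line has no solutions. Associate with each line the indicator $u$ that it is false, so that $\pn u\le K$ for some $1\le K=O(n\log n)$. An inference gives $u\le\max(u_1,u_2)$, and
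\[
u_1+u_2-u=(u_1+u_2-u_1u_2-u)+u_1u_2 .
\]
Both terms on the right take values in $\{0,1\}$, so each is its own square. Their norms are at most $4K^2$ and $K^2$. If $\delta n$ is the strength, we get
\[
\pE u\le\pE u_1+\pE u_2+17K^42^{-\delta n}.
\]
Now $\pE u=0$ at the leaves and $\pE u=1$ at the root. Summing over the tree shows that there are at least $2^{\delta n}/(17K^4)$ inferences.
\end{proof}

The rest of this section proves Lemma~\ref{lem:main}.

\subsection{Definition of $\pE$}

Take $\omega$, $L_\omega$ and $\eta$ from Lemma~\ref{lem:restrict}. Apply Section~\ref{sec:extend} to each $L_\omega$ with $\kappa=\eta/2$, obtaining $F_\omega$ and $\Lambda_\omega$. Define
\[
\pE f=\E_\omega\,\Lambda_\omega(R_\omega f).
\]
Up to degree $\delta_1n$ this equals $\E_\omega L_\omega(R_\omega f)$. It is a pseudo-expectation there, since $R_\omega(p^2)$ is an average of squares of polynomials of degree at most $\deg p$. Its clause distributions are those of Lemma~\ref{lem:restrict}. It remains to bound $\pE\,p^2$ from below for arbitrary $p$.

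Write $\theta^\omega$ for the live coordinates of $\theta$. Let $\zeta_\omega(\theta)$ be the product of $e^{\ii\theta_jx_j}$ over the fixed variables, evaluated at their fixed values. Then $R_\omega e_\theta=\zeta_\omega(\theta)\,e_{\theta^\omega}\prod_{u\in U_\omega}\cos\theta_u$. Put
\[
\Phi(\theta)=\E_\omega\Big[\zeta_\omega(\theta)\,F_\omega(\theta^\omega)\prod_{u\in U_\omega}\cos\theta_u\Big].
\]
Since $|\cos a|\le1-\frac12\sin^2a$, Lemma~\ref{lem:extend} and part 1 of Lemma~\ref{lem:restrict} give, for every $\theta$,
\begin{equation}\label{eq:close}
|\pE\, e_\theta-\Phi(\theta)|\le2^{-\delta_1n}e^{\eta w(\theta)/2}\cdot2e^{-\eta w(\theta)/2}=2^{1-\delta_1n}.
\end{equation}

\subsection{Localization}

The next identity supplies the rank-one kernels.

\begin{lemma}\label{lem:cos}
For real $a,b$ and a uniformly random angle $\psi$,
\[
2\,\E\big[\cos(a-\psi)\cos(b-\psi)\big]=\cos(a-b),\qquad
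2\,\E\big|\cos(a-\psi)\cos(b-\psi)\big|\le1-\tfrac18\sin^2(a-b).
\]
\end{lemma}

\begin{proof}
The identity is the product formula for cosines. For the inequality, write $y=\cos(a-\psi)$ and $z=\cos(b-\psi)$. Then $\E y^2=\E z^2=\frac12$ and $y^2-z^2=-\sin(a-b)\sin(a+b-2\psi)$. Hence
\[
1-2\,\E|yz|=\E(|y|-|z|)^2\ge\tfrac14\E(y^2-z^2)^2=\tfrac18\sin^2(a-b).\qedhere
\]
\end{proof}

\begin{lemma}[Localization]\label{lem:local}
For any $\theta_1,\dots,\theta_N\in\R^n$ and complex $c_j$ with $\sum_j|c_j|=1$,
\[
\sum_{j,l}c_j\bar c_l\,\Phi(\theta_j-\theta_l)\ \ge\ -2^{1-D/4}-8e^{-\eta\beta n/32}.
\]
\end{lemma}

\begin{proof}
Choose independent uniform angles $\psi_u$, and set
\[
b_j=c_j\,\zeta_\omega(\theta_j)\prod_{u\in U_\omega}\sqrt2\cos(\theta_{j,u}-\psi_u),\qquad
G_{jl}=F_\omega(\theta_j^\omega-\theta_l^\omega).
\]
The matrix $G$ is Hermitian, and $|G_{jl}|\le2$ by \eqref{eq:bounded}. By Lemma~\ref{lem:cos}, the sum in question equals $\E_{\omega,\psi}\sum_{j,l}b_j\bar b_lG_{jl}$.

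Call $j$ and $l$ \emph{far} if $w(\theta_j-\theta_l)>\beta n/4$. Let
\[
M=\sum_j|b_j|,\qquad X=\sum_{(j,l)\text{ far}}|b_j||b_l| .
\]
Lemma~\ref{lem:cos} gives
\[
\E_\psi|b_jb_l|\le|c_jc_l|\prod_{u\in U_\omega}\big(1-\tfrac18\sin^2(\theta_{j,u}-\theta_{l,u})\big).
\]
Therefore $\E M^2\le1$ and, by part 1 of Lemma~\ref{lem:restrict}, $\E X\le2e^{-\eta\beta n/32}$.

Fix $\omega$ and $\psi$ with $M>0$. Averaging over $j$ with weights $|b_j|/M$, we find an index $j_0$ such that the indices $l$ far from $j_0$ have $\sum|b_l|\le X/M$. Let $J$ be the set of indices that are not far from $j_0$. The terms $b_j\bar b_lG_{jl}$ outside $J\times J$ have total absolute value at most $2\cdot2M\cdot X/M=4X$.

For $j,l\in J$, the triangle inequality gives $w(\theta_j-\theta_l)\le\beta n$. So
\[
\sum_{j,l\in J}b_j\bar b_lG_{jl}=L_\omega|f|^2,\qquad\text{where } f=\sum_{j\in J}b_j\,e_{\theta_j^\omega-\theta_{j_0}^\omega}.
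\]
By \eqref{eq:star}, $\|f\|_*\le Me^{\sqrt\beta\,n}$. Lemma~\ref{lem:trunc} and \eqref{eq:beta} then give $L_\omega|f|^2\ge-2^{1-D/4}M^2$. Altogether,
\[
\sum_{j,l}b_j\bar b_lG_{jl}\ge-2^{1-D/4}M^2-4X .
\]
This also holds when $M=0$. Taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $p=\sum_jc_je_{\theta_j}$ be real, so that $p^2=\sum_{j,l}c_j\bar c_l\,e_{\theta_j-\theta_l}$. By \eqref{eq:close} and Lemma~\ref{lem:local},
\[
\pE\,p^2\ \ge\ -\big(2^{1-\delta_1n}+2^{1-D/4}+8e^{-\eta\beta n/32}\big)\Big(\sum_j|c_j|\Big)^2 .
\]
Choose $0<\delta<\delta_1$ so that the first factor is at most $2^{-\delta n}$ for large $n$, and take the infimum over representations of $p$.
\end{proof}

\appendix

\section{Distributions that satisfy a parity}\label{sec:parity}

The following observation shows that the loss of $\e$ in Theorem~\ref{thm:main} cannot be avoided for all $\mu$.

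\begin{observation}\label{obs:parity}
Suppose $\prod_{i\in J}y_i=b$ on $\supp\,\mu$, for some nonempty $J\subseteq[k]$ and sign $b$. Let $\I_n$ have $O(n)$ clauses and satisfy part 1 of Theorem~\ref{thm:main} with $\e<1/2$. Then a degree-free pseudo-expectation under which every clause has distribution $\mu$ has strength $O(\log n)$.
\end{observation}

\begin{proof}
Let $h_C=b\prod_{i\in J}C(x)_i$. By part 1, the parity equations $h_C=1$ have no common solution. By linear algebra, some $\ell=O(n)$ of these signed monomials satisfy $h_1\cdots h_\ell=-1$ identically. Put $\phi_0=1$ and $\phi_j=h_1\cdots h_j$. Since $(\phi_j-\phi_{j-1})^2=2-2h_j$ and $\sum_j(\phi_j-\phi_{j-1})=-2$,
\[
\sum_{j=1}^\ell(\phi_j-\phi_{j-1}+2/\ell)^2=\sum_{j=1}^\ell(2-2h_j)-4/\ell .
\]
Each squared function has norm at most $4$, and $\pE h_j=1$. So strength $d$ requires $4/\ell\le16\ell\,2^{-d}$.
\end{proof}

\section{Constructing nice instances}\label{sec:nice}

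\begin{proof}[Proof of Lemma~\ref{lem:random}]
Let $\xi=1/(200k)$ and $v=\lfloor(k-1-\xi)s\rfloor$. The probability that some $s$ clauses lie within $v$ variables is at most
\[
\binom{\Delta n}s\binom nv\Big(\frac vn\Big)^{ks}\le\big(K(s/n)^\xi\big)^s
\]
for a constant $K=K(k,\Delta)$. For small $\alpha$, the sum over $1\le s\le\alpha n$ is $o(1)$.

The expected number of cycles of length $\ell$ is at most $(k^2\Delta)^\ell$. For small $\alpha$, Markov's inequality shows that with probability $1-o(1)$ at most $\sqrt n$ clauses lie on cycles shorter than $\alpha\log n$. By Chebyshev's inequality, the squared degrees of the variables sum to $O(n)$ with probability $1-o(1)$. In that case only $O(n/B)$ clauses contain a variable of degree above $B$.
\end{proof}

For Corollary~\ref{cor:cnf} the bad clauses must be satisfied rather than deleted.

\begin{lemma}\label{lem:subst}
For every $k\ge3$ and $\Delta>0$ there are $\alpha',B'>0$ such that the following holds with probability $1-o(1)$ for a random $k$-CNF of density $\Delta$. Some substitution of constants and literals makes certain clauses identically true and turns the others into an $(\alpha',B')$-nice $k$-CNF on $n$ variables.
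\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:random} with $\gamma$ much smaller than $\alpha$, and let $\xi=1/(200k)$. Let $A_0$ be the set of variables of bad clauses, and start with $A=A_0$. Repeat the following steps while possible.
\begin{itemize}
\item Absorb into $A$ a clause that is not inside $A$ but has at least two variables in $A$.
\item Absorb two clauses that each have exactly one variable in $A$ and that share a variable outside $A$.
\end{itemize}
After $s$ clauses are absorbed, $|A|\le|A_0|+(k-3/2)s$. As long as $s\le\alpha n$, expansion forces $s\le3|A_0|$. So the process stops with $|A|\le3k|A_0|<\alpha n-1$. By expansion, at most $|A|$ clauses lie inside $A$, and they satisfy Hall's condition. Fix $x_A$ so as to satisfy all of them.

Every other clause that meets $A$ does so in one variable, and these \emph{boundary} clauses are pairwise disjoint outside $A$. In each of them choose two literals outside $A$, and merge their variables so that the literals become complementary. The boundary clauses are now identically true.

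The clauses disjoint from $A$ remain, and we keep unused variables as isolated ones. Neither the remaining nor the boundary clauses are bad. Hence each remaining clause still has $k$ distinct variables, and degrees are at most $2B$. A cycle of length $\ell$ after merging comes from a cycle of length at most $2\ell$ in the original formula, so the girth is at least $(\alpha/2)\log n$.

Finally, take $s\le\alpha n/k$ remaining clauses. Let $s'\le ks/2$ count the merged pairs both of whose members they covered before merging. Together with the corresponding boundary clauses, they covered at least $(k-1-\xi)(s+s')$ variables. Dropping those boundary clauses and merging loses at most $(k-1)s'$ variables. At least $(k-1-k\xi)s=(k-1-1/200)s$ variables are left.
\end{proof}

\end{document}
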